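\documentclass[12pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\lau}[1]{(\!(#1)\!)}
\newcommand{\pow}[1]{[\![#1]\!]}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\gr}{gr}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{defi}[thm]{Definition}
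\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}

\title{The closed fibre determines the tame Galois group of a two-dimensional field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be the function field of a curve over a complete discretely valued field, or the fraction field of a complete normal local domain of dimension two, with perfect residue field $k$. We prove that the tame Galois group of $K$, with the decomposition groups of its places, depends only on the reduced closed fibre of a regular model. Thus $\Q_p(x)$, $\F_p\lau{t}(x)$, $\F_p\lau{x,y}$ and $\Frac\Z_p\pow{x}$ have the same tame Galois theory, and $\Q\lau{x,y}$ and $\Q\lau{t}(x)$ have isomorphic absolute Galois groups. The converse holds when $k$ is a number field or an $\ell$-adic field. We deduce a transfer principle for weak approximation for finite groups.
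\end{abstract}

\section{Introduction}

By the theorem of Neukirch and Uchida, a number field is determined by its absolute Galois group. Tame extensions of local fields behave in the opposite way. The tame Galois group of a complete discretely valued field depends only on the residue field, so it does not distinguish $\Q_p$ from $\F_p\lau{t}$. We show that this second behaviour persists for a class of fields that have infinitely many places and a global arithmetic of their own.

Fix a perfect field $k$ of characteristic $p\geq 0$. A \emph{two-dimensional field over $k$} is a field $K$ given in one of two ways:
\begin{itemize}
\item[(a)] $K$ is the function field of a smooth projective geometrically connected curve $C$ over the fraction field of a complete discrete valuation ring $A$ with residue field $k$;
\item[(b)] $K$ is the fraction field of a complete normal local domain $A$ of dimension two with residue field $k$, and $C$ is the punctured spectrum of $A$.
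\end{itemize}
The ring $A$ may have mixed characteristic. The \emph{places} of $K$ are the closed points of $C$.

The arithmetic of these fields has been studied through patching \cite{HHK} and through duality theorems \cite{CTH,Izq}. The answers tend to be the same for both types and, away from $p$, in equal and in mixed characteristic. For instance, when $k=\mathbf{C}$, Gambardella \cite{Gam} proves for both types a reocurrence theorem for decomposition groups, and applies it to weak approximation for finite groups. Statements of this kind involve only a Galois group and its decomposition subgroups. Our purpose is to find out what this object depends on.

A \emph{model} of $K$ is a regular integral scheme $\X$, projective over $A$ and with function field $K$, whose reduced closed fibre $E$ is a divisor with strict normal crossings. The components of the closed fibres of all models define the \emph{vertical valuations} of $K$. A finite separable extension is \emph{tame} if it is tamely ramified at all places and all vertical valuations. We write $\Gamma_K^t$ for the corresponding quotient of the absolute Galois group $\Gamma_K$. It surjects onto $\Gamma_k$ and onto every finite quotient of $\Gamma_K$ of order prime to $p$. If $p=0$, then $\Gamma_K^t=\Gamma_K$.

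\begin{thmx}[Theorem \ref{main}]\label{A}
Let $K$ and $K'$ be two-dimensional fields over $k$, of any type and any characteristic. Suppose that they have models whose reduced closed fibres are isomorphic as $k$-curves. Then there are an isomorphism $\Gamma_K^t\simeq\Gamma_{K'}^t$ over $\Gamma_k$ and a bijection between the places of $K$ and of $K'$ under which the decomposition groups correspond.
\end{thmx}

Nothing is assumed about the multiplicities or the normal bundles of the components. The four fields
\[
\Q_p(x),\qquad \F_p\lau{t}(x),\qquad \F_p\lau{x,y},\qquad \Frac\Z_p\pow{x}
\]
have models with closed fibre $\PP^1_{\F_p}$, so their tame Galois groups are isomorphic. Their full Galois groups are not all isomorphic, as one sees from the cohomological $p$-dimension. For every field $k$ of characteristic zero we get an isomorphism of absolute Galois groups
\[
\Gamma_{k\lau{x,y}}\simeq\Gamma_{k\lau{t}(x)}.
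\]

Over arithmetic residue fields of characteristic zero, Theorem \ref{A} accounts for all pairs of fields with the same Galois group over $\Gamma_k$. Recall that $k$ is \emph{sub-$\ell$-adic} if it embeds in a finitely generated extension of $\Q_\ell$.

\begin{thmx}[Theorems \ref{main} and \ref{converse}]\label{B}
Let $K$ and $K'$ be two-dimensional fields over a sub-$\ell$-adic field $k$. Then $\Gamma_K\simeq\Gamma_{K'}$ over $\Gamma_k$ if and only if $K$ and $K'$ have models with $k$-isomorphic reduced closed fibres.
\end{thmx}

Theorem \ref{A} reduces tame Galois-theoretic questions over any two-dimensional field to semistable curves over $k\lau{t}$. We spell this out for weak approximation (Theorem \ref{transfer}) and for quadratic forms (Corollary \ref{witt}). We also obtain a global form of reocurrence (Proposition \ref{reoc}).

The absolute Galois group of a field of type (b) is known to be semi-free \cite{HS,Pop}. For type (a) there are van Kampen theorems \cite{HHKPS}, based on the patching of \cite{HH}, and Proposition \ref{patch} is a variant of these. If ramification is confined to a fixed finite set of places, the description of tame covers by the closed fibre and its first-order data is classical \cite{Mum,GM,Sai}. In that setting the group does depend on the normal bundles. The main point of Theorem \ref{A} is that this dependence disappears when all places are allowed to ramify. We move a discrepancy of normal bundles along an infinite tree of blow-ups, in such a way that it tends to zero in $\widehat\Z$. The price is that inertia groups are not always preserved (Remark \ref{inertia}), a feature also seen in Witt equivalence of global fields \cite{PSCL}.

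De Felipe \cite{dF} proved an independence result of a similar kind for the topology of the valuation space of a surface singularity. The substitution \eqref{mutation} has the form of a mutation of cluster varieties \cite{GHK}. The proof of the converse uses Neukirch's method for recognizing decomposition groups \cite[Chapter XII]{NSW} and a theorem of Mochizuki \cite{Moc}.

\subsection*{Organization of the article}
Section \ref{secpatch} describes tame covers by local data. Section \ref{seclocal} compares the tame covers of two complete regular local rings and contains the main construction (Theorem \ref{shear}). Theorems \ref{A} and \ref{B} are proved in Section \ref{secmain}. The applications are in Section \ref{secapp}.

\subsection*{Notation and conventions}
\noindent\textbf{Covers:} A \emph{cover} is a finite \'etale scheme. \emph{Constant} covers are those pulled back from covers of $A$, or equivalently of $k$. A \emph{root} always means an $n$-th root with $n$ prime to $p$, a condition that is empty if $p=0$. We put $\widehat\Z'(1)=\varprojlim\mu_n$ over these $n$.

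All our functors commute with the formation of constant covers, and all isomorphisms of functors are the identity on constant covers. So an equivalence, up to isomorphism, amounts to an isomorphism of Galois groups over $\Gamma_k$, up to conjugation by an element that acts trivially on $\bar k$.\vspace{1ex}

\noindent\textbf{Schemes:} Blow-ups are blow-ups of closed points. We use freely that models exist \cite{Lip}, that any two are dominated by a third through blow-ups, and that any divisor on a model acquires strict normal crossings after blow-ups. ``Almost all'' means all but finitely many.

\section{Patching tame covers}\label{secpatch}

Let $\X$ be a model of $K$. We index the components $E_v$ of $E$ by their valuations $v$, which we call \emph{vertices}. We use three kinds of local fields:
\begin{itemize}
\item for a vertex $v$, the completion $K_v$;
\item for a closed point $P$, the fraction field $K_P$ of $R_P=\widehat{\mathcal O}_{\X,P}$, which is of type (b) over $k(P)$;
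\item for a \emph{flag} $(v,P)$, that is, for $P\in E_v$, the completion $K_{v,P}$ of $K_P$ along $E_v$.
\end{itemize}
The field $K_{v,P}$ contains $K_v$ and $K_P$. It is henselian for a valuation of rank two with residue field $k(P)$. It does not change if we blow up $P$ and pass to the strict transform of $E_v$. By \emph{parameters} at $P$ we mean regular parameters $(x,y)$ of $R_P$ such that $E$ is given by $x=0$ or by $xy=0$.

The closure of a place is finite over $A$, hence local, so it passes through exactly one closed point. Since $A$ is complete, the places through $P$ correspond bijectively to the height one primes of $R_P$ that are not branches of $E$, and the completions are the same.

We write $\Cov(K)$ and $\Cov(K_P)$ for the categories of tame covers. We write $\Cov(K_{v,P})$ for the covers that are tamely ramified for the valuation of rank two. Finally, $\Cov(K_v)$ consists of the tamely ramified covers of $K_v$ whose restrictions lie in $\Cov(K_{v,P})$ for all $P\in E_v$.

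\begin{lemma}\label{kummer}
Let $R$ be a complete regular local ring with residue field $k$, regular parameters $(x,y)$ and fraction field $F$. A cover of $F$ that is unramified away from $xy=0$ and tamely ramified along $xy=0$ is split by constants and roots of $x$ and $y$. We call it \emph{Kummer}. Such a cover is tame. Restriction is an equivalence from Kummer covers to covers of the completion of $F$ at $(x)$ that are tamely ramified for the valuation of rank two.
\end{lemma}
\begin{proof}
The first assertion is Abhyankar's lemma \cite[XIII, 5.2 and 5.3]{SGA1}. Both categories then consist of the finite sets with a continuous action of $\widehat\Z'(1)^2\rtimes\Gamma_k$.
\end{proof}

Resolving the branch locus by blow-ups, we see that tame covers of $K$ and of $K_P$ restrict to objects of $\Cov(K_{v,P})$.

To compare fields of different characteristics we use graded rings. Let $M$ be a henselian valued field with value group $\Z^r$ and residue field $\kappa$ of characteristic $p$. Its associated graded ring $\gr M$ is a ring of Laurent polynomials over $\kappa$ in $r$ parameters. The following fact is classical; see \cite{Del,HW}.

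\begin{lemma}\label{graded}
The functor $\gr$ is an equivalence from tamely ramified covers of $M$ to covers of $\gr M$ that are split by a separable extension of $\kappa$ and roots of the parameters. It commutes with extensions of valued fields and with composition of valuations.
\end{lemma}
\begin{proof}
The maximal tamely ramified extension of $M$ is obtained from the maximal unramified one by adjoining roots of the parameters. Its graded ring is obtained from $\gr M$ by the corresponding operations. Both have Galois group $\widehat\Z'(1)^r\rtimes\Gamma_\kappa$. The compatibilities hold for these extensions and follow in general by descent.
\end{proof}

So an isomorphism $\theta:\gr M\to\gr M'$ that preserves the residue fields and the homogeneous elements induces a canonical equivalence $[\theta]$ between tamely ramified covers. An isomorphism $\theta_v:\gr K_v\to\gr K'_v$ that extends an isomorphism of curves induces isomorphisms $\theta_{v,P}:\gr K_{v,P}\to\gr K'_{v,P}$. The functors $[\theta_v]$ and $[\theta_{v,P}]$ commute with restriction.

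In the same way, a Kummer cover $Y$ as in Lemma \ref{kummer} corresponds to a cover $Y^\circ$ of $k[x^{\pm1},y^{\pm1}]$. If $M$ contains $F$ and its valuation is centred at the closed point of $R$, then canonically
\begin{equation}\label{basechange}
\gr(Y\otimes_FM)=Y^\circ\otimes_{k[x^{\pm1},y^{\pm1}]}\gr M .
\end{equation}

\begin{defi}
A \emph{family} on $\X$ consists of objects $Y_v\in\Cov(K_v)$ and $Y_P\in\Cov(K_P)$, for all vertices and closed points, with an isomorphism between $Y_v$ and $Y_P$ over $K_{v,P}$ for each flag. It is \emph{clean} at $P$ if $Y_P$ is unramified away from $E$.
\end{defi}

\begin{prop}\label{patch}
Restriction is an equivalence from $\Cov(K)$ to the category of families that are clean at almost all points.
\end{prop}
\begin{proof}
Let $L/K$ be a finite Galois extension with group $H$. Let $\mathcal Z$ be the normalization of $\X$ in $L$, and $Z$ its reduced closed fibre. The rings $\widehat{\mathcal O}_{\mathcal Z,z}$, for $z\in Z$ closed or generic, are normal by excellence. Call a family \emph{$L$-\'etale} if its pull-back extends to covers of all these rings.

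Ignore tameness for a moment. By Galois descent and Hensel's lemma, an $L$-\'etale family is an $H$-equivariant collection of covers of the rings $\widehat{\mathcal O}_{Z,z}$, glued along the branches of $Z$. By formal gluing, this is an $H$-equivariant cover of $Z$. By \cite[X, 2.1]{SGA1}, it is an $H$-equivariant cover of $\mathcal Z$, that is, a cover of $K$ whose pull-back is \'etale over $\mathcal Z$. Since tameness can be tested over the fields $K_P$, this equivalence preserves it. Taking for $L$ a splitting field of two given covers, we obtain full faithfulness.

Now let $Y$ be a family of degree $d$ that is clean at almost all points. It is ramified at finitely many places. Suppose first that these places and $E$ form a divisor $D$ with strict normal crossings. Let $n$ be the prime-to-$p$ part of $d!$. Choose finitely many elements of $K^*$ that include a local equation of each component of $D$ at each of its points. Let $L$ be generated by all their $n$-th roots. By Lemma \ref{kummer} the family is $L$-\'etale, so it comes from $K$.

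In general this applies after some blow-ups, and gives a cover $\widetilde Y$ of $K$ that induces the pull-back of $Y$. For each point $P$ that was blown up, full faithfulness for the field $K_P$ gives an isomorphism $\widetilde Y\otimes K_P\simeq Y_P$. It respects the gluing, because the fields $K_{v,P}$ have not changed.
\end{proof}

\section{Two local comparison theorems}\label{seclocal}

An equivalence $\Phi:\Cov(K)\to\Cov(K')$ \emph{respects places} if there is a bijection $\phi$ from the places of $K$ to those of $K'$ such that, for all $Y$ and $\p$,
\[
Y(K_\p)\neq\emptyset\iff\Phi(Y)(K'_{\phi(\p)})\neq\emptyset .
\]
The associated isomorphism then carries a decomposition group of $\p$ to one of $\phi(\p)$. Indeed, let two closed subgroups of a profinite group have fixed points on the same finite sets. Then their images in each finite quotient are conjugate, and they are conjugate by compactness.

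\begin{defi}
A \emph{correspondence} between models $\X$ and $\X'$ consists of a $k$-isomorphism $E\simeq E'$, which we treat as an identification, and of isomorphisms of graded $k(E_v)$-algebras $\theta_v:\gr K_v\to\gr K'_v$. Parameters $(x,y)$ and $(x',y')$ at $P$ are \emph{matched} if $\theta_{v,P}(x)=x'$ and $\theta_{v,P}(y)=y'$ for every $v$ through $P$. We require that matched parameters exist at every node of $E$.
\end{defi}

At a smooth point $P$ of $E$, choose $y$ and $y'$ with the same restriction to $E_v$. After multiplying $x'$ by a unit we have
\[
\theta_{v,P}(x)=x'y'^{\,s},\qquad\theta_{v,P}(y)=y'
\]
for an integer $s$, the \emph{shear} at $P$. It does not depend on the choices, and it vanishes at almost all points.

For the rest of this section, $R$ and $R'$ are complete regular local rings of dimension two with residue field $k$. Their fraction fields are $F$ and $F'$, and we fix regular parameters $(x,y)$ and $(x',y')$.

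\subsection{Points without shear}

\begin{prop}\label{noshear}
There is an equivalence $\Phi:\Cov(F)\to\Cov(F')$ that respects places, with $\phi((x))=(x')$ and $\phi((y))=(y')$, and has the following properties.
\begin{enumerate}
\item A cover $Y$ is unramified at $\p$ if and only if $\Phi(Y)$ is unramified at $\phi(\p)$.
\item Over the completions at $(x)$ and at $(y)$, the functor $\Phi$ is compatible with $[x\mapsto x',\ y\mapsto y']$.
\end{enumerate}
\end{prop}
\begin{proof}
\textbf{Step 1:} matching the infinitely near points.

Blow up both closed points, and let $e$ be the exceptional vertex. The formulas $\theta_e(x)=x'$ and $\theta_e(y)=y'$ define a correspondence without shear. More generally, the same formulas, applied to matched parameters at a point $P$, extend a correspondence without shear to the blow-ups at $P$, again without shear.

We choose matched parameters at every infinitely near point once and for all, by induction on its level. At the points on the strict transforms of the two axes, we choose monomials in $x,y$ and the same monomials in $x',y'$. This identifies the infinitely near points of $R$ and of $R'$, preserving residue fields and nodes. Models obtained by blowing up corresponding points come with a correspondence without shear.

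\textbf{Step 2:} matching the places.

A place determines the infinite chain of points through which its strict transforms pass. By embedded resolution, distinct places give distinct chains. Moreover, from some point on, the chain consists of smooth points of the closed fibre that all have the same residue field.

Conversely, consider a chain with this property from the point $P$ on, and let $(\xi,\eta)$ be parameters at $P$. The following points have parameters $(\xi,\eta/\xi-a_1)$, $(\xi,(\eta/\xi-a_1)/\xi-a_2)$, and so on, with $a_i\in R_P$. So the chain is that of the place $\eta=\sum a_i\xi^i$. We obtain the bijection $\phi$. It preserves the property of being transversal to the closed fibre at a given smooth point.

\textbf{Step 3:} covers unramified outside a finite set.

Let $S$ be a finite set of places and $\Cov_S(F)$ the category of tame covers unramified outside $S$. Choose a model on which the places of $S$ are transversal to $E$ at distinct smooth points. By Proposition \ref{patch}, $\Cov_S(F)$ is the category of families whose components $Y_P$ are unramified away from $E$ and $S$.

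Suppose that $\p\in S$ passes through $P$, where the chosen parameters are $(\xi,\eta)$ and $(\xi',\eta')$. The places $\p$ and $\phi(\p)$ have the same next point. So they have equations with linear parts $\eta+a\xi$ and $\eta'+a\xi'$ for the same $a\in k(P)$. Replacing $\eta$ and $\eta'$ by these equations gives matched parameters that define the same correspondence on the blow-up.

Thus every $Y_P$ is Kummer for matched parameters, and the family is described by the covers $\gr Y_v$ and $Y_P^\circ$ with their gluing. Transporting these by the correspondence gives an equivalence
\[
\Phi_S:\Cov_S(F)\to\Cov_{\phi(S)}(F').
\]
By \eqref{basechange}, the pull-back of a family to a blow-up is computed by base change along maps of graded rings, and the correspondence commutes with these maps. Hence $\Phi_S$ does not depend on the model, up to isomorphism, and it is the restriction of $\Phi_{S_1}$ if $S\subseteq S_1$.

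For $\p\in S$ through $P$, Lemma \ref{kummer} identifies the restriction of $Y$ to $F_\p$ with $Y_P^\circ$. So $\Phi_S$ preserves the existence of a point over the completion at $\p$, and it satisfies (2) when $S$ contains the two axes.

\textbf{Step 4:} passing to the limit.

The group isomorphisms that represent $\Phi_S$ form one orbit under conjugation by a compact group. These orbits form an inverse system of non-empty compact sets. An element of the limit is an isomorphism $\Gamma_F^t\simeq\Gamma_{F'}^t$, and it defines $\Phi$. At each level, the conjugating elements that express (2) form a non-empty compact set, so (2) holds in the limit. The other properties concern one cover and one place at a time, and follow from Step 3.
\end{proof}

\subsection{Removing a shear}

\begin{thm}\label{shear}
Let $s\in\Z$. There is an equivalence $\Cov(F)\to\Cov(F')$ that respects places, with $\phi((x))=(x')$, and is compatible with $[x\mapsto x'y'^{\,s},\ y\mapsto y']$ over the completions at $(x)$ and $(x')$.
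\end{thm}

We start with a lemma about lattices. Put $m=(0,1)$. A \emph{ladder} is a sequence of vectors $u_i=(a_i,b_i)\in\Z^2$, for $i\geq0$, such that
\[
u_0=(1,0),\qquad a_i>0,\qquad\det(u_i,u_{i+1})=1,\qquad b_i/a_i\to\infty .
\]
Define integers $c_i$ by $u_1=(c_0,1)$ and $u_{i-1}+u_{i+1}=c_iu_i$ for $i\geq1$. The slopes increase, and consecutive slopes differ by $1/(a_ia_{i+1})$, so no integer lies strictly between them. Hence $a_r=1$ for infinitely many $r$.

\begin{lemma}\label{ladders}
Let $s\in\Z$ and $N\geq1$. There are ladders $(u_i)$ and $(u_i')$ with $c_0-c_0'=s$ such that the integers $s_i=c_i'-c_i$, for $i\geq1$, satisfy the following.
\begin{enumerate}
\item $N$ divides every $s_i$, and each positive integer divides almost all $s_i$.
\item If $s_i\neq0$, then $a_i\geq2$ and $a_i'\geq2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with $u_1=(c_0,1)$ and $u_1'=(c_0-s,1)$, where both first coordinates are at least $2$. Suppose that at stage $j$ both sequences are defined up to the index $r$, with $a_r,a_r'\geq2$. Let $g\in\mathrm{SL}_2(\Z)$ send $(u_{r-1},u_r)$ to $(u_{r-1}',u_r')$. For $t\in\Z$ put
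\[
g_t(w)=g(w)+t\det(u_r,w)\,u_r' .
\]
Then $g_t\in\mathrm{SL}_2(\Z)$, $g_t(u_r)=u_r'$ and $g_t(m)=g(m)+ta_ru_r'$. Take for $t$ a multiple of $N\cdot j!$ so large that $g_t(m)$ has positive first coordinate. Then the same holds for $g_t(w)$ whenever $w\neq0$ lies in the cone spanned by $u_r$ and $m$.

Let $w=(2,b)$ with $b$ odd and large. Then $w$ lies inside this cone, its slope exceeds $j$, and $g_t(w)$ has first coordinate at least $2$. Choose a regular subdivision $u_r,u_{r+1},\dots,u_{r'}=w$ of the cone spanned by $u_r$ and $w$, and put $u_i'=g_t(u_i)$ for $r<i\leq r'$. We get $s_r=t$, and $s_i=0$ for $r<i<r'$.

At the next stage we exchange the roles of the two sequences. In this way the slopes tend to infinity on both sides.
\end{proof}

A ladder defines an infinite chain of rational curves over the closed point of $R$, which we call its \emph{base point}. The curve $E_i$ corresponds to the monomial valuation that takes the values $a_i$ on $x$ and $b_i$ on $y$, and $E_0$ is the strict transform of $x=0$. If $a_r=1$, then $u_0,\dots,u_r,m$ is a regular subdivision of the quadrant. So $E_1,\dots,E_r$ are the exceptional curves of a sequence of blow-ups \cite[\S\S2.5--2.6]{Ful}. The place $y=0$, the \emph{axis} of the ladder, then meets $E_r$ transversally.

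Put $Q_i=E_{i-1}\cap E_i$ and
\[
(\xi_1,z_1)=(y,\ xy^{-c_0}),\qquad(\xi_{i+1},z_{i+1})=(z_i^{-1},\ \xi_iz_i^{c_i}).
\]
These are regular parameters at the points $Q_i$. The function $z_i$ is a coordinate on $E_i\simeq\PP^1_k$, with $Q_i$ at $0$ and $Q_{i+1}$ at $\infty$. Away from $Q_{i+1}$, the function $\xi_i$ is a local equation of $E_i$.

Given two ladders as in Lemma \ref{ladders}, we define $\theta_i$ on the graded ring of $E_i$, for $i\geq1$, by
\begin{equation}\label{mutation}
\theta_i(z_i)=z_i',\qquad\theta_i(\xi_i)=\xi_i'(1+z_i')^{s_i}.
\end{equation}
Then $\theta_i(z_{i+1})=z_{i+1}'(1+1/z_i')^{s_i}$. So $\theta_i$ matches the parameters above at $Q_i$ and at $Q_{i+1}$. On $E_0$, the substitution $x\mapsto x'y'^{\,s}$, $y\mapsto y'$ sends $(\xi_1,z_1)$ to $(\xi_1',z_1')$, since $c_0-c_0'=s$. Thus the shear $s$ has disappeared. In exchange, $\theta_i$ has shear $s_i$ at the point $z_i=-1$, for the parameters $(\xi_i,1+z_i)$ and $(\xi_i',1+z_i')$. It has no shear elsewhere.

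We now repeat the construction at every point where a non-zero shear has appeared. We treat these points one at a time, in an order in which each is eventually reached, and we use $N=j!$ for the $j$-th pair of ladders. The result is a pair of isomorphic trees of rational curves $\T$ and $\T'$. We write $\xi_v,z_v,s_v$ for the data attached to a vertex $v$. By Lemma \ref{ladders}(1),
\begin{equation}\label{tozero}
\text{each positive integer divides $s_v$ for almost all vertices $v$.}
\end{equation}
In these trees, the base point of each ladder is replaced by the point $Q_1$ of that ladder. So every point of $\T$ has matched parameters. The curve $E_0$ of the first ladder is the place $(x)$, and we do not count it as a vertex.

\begin{lemma}\label{places}
A place of $F$ passes through the base points of finitely many ladders. Either it is the axis of exactly one ladder, or it passes through exactly one point of $\T$. The same holds for $F'$.
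\end{lemma}
\begin{proof}
The place $(x)$ passes through the point $Q_1$ of the first ladder. Let $\q$ be another place. Suppose that it passes through the base point of a ladder and is not its axis. Let $(\alpha,\beta)$ be the valuations, in the residue field of $\q$, of the two parameters at the base point. They are positive integers.

If $(\alpha,\beta)$ lies strictly between the rays of $u_{i-1}$ and $u_i$, then $\q$ passes through $Q_i$. Otherwise it lies on the ray of some $u_i$ with $i\geq1$. In that case $\q$ meets $E_i$ away from $Q_i$ and $Q_{i+1}$, and $\xi_i$ has valuation $\alpha/a_i$. If the point of intersection is the base point of a further ladder, then $a_i\geq2$ by Lemma \ref{ladders}(2), so the new value of $\alpha$ is smaller. This can happen only finitely many times.
\end{proof}

We define families on $\T$, and cleanliness, as on a model. A family is \emph{toric} at $v$ if $Y_v$ is split by constants and roots of $\xi_v$ and $z_v$.

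\begin{lemma}\label{infinite}
Restriction is an equivalence from $\Cov(F)$ to the category of families on $\T$ that are clean at almost all points and toric at almost all vertices.
\end{lemma}
\begin{proof}
Take finitely many ladders, including the ancestors of each. Stop each of them at an index $r$ with $a_r=1$, beyond the vertices that carry other chosen ladders. This gives a model $\W$ of $F$, which we call a \emph{truncation}.

The closed points of $\W$ are points of $\T$, except for finitely many \emph{cut points}. These are the base points of omitted ladders and the points where the axes of the chosen ladders meet the closed fibre. A cut point $B$ lies on one vertex $v$. It has parameters $(x_B,y_B)$ that define $E_v$ and the axis through $B$, and they are monomials in the base parameters of that ladder. Above $B$ lies a subtree $\T_B$ of $\T$. It begins with a node $Q\in E_v$, and $F_{v,Q}=F_{v,B}$. We make two observations.

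(i) \emph{A cover of $F$ that is Kummer at $B$ is clean and toric throughout $\T_B$.} It is split by constants and roots of $x_B$ and $y_B$. On the ladder that starts or continues at $B$, these two functions are monomials in $\xi_w$ and $z_w$, for every vertex $w$. At the base point of any further ladder, each of them is a unit times a power of the first parameter. Units have roots over a constant extension, so the claim follows.

(ii) \emph{If two families are clean and toric throughout $\T_B$, then a morphism between them over $F_{v,Q}$ extends uniquely over $\T_B$.} By Lemma \ref{kummer}, restriction of clean covers from a point to a flag is fully faithful. The same holds for restriction of toric covers from a vertex $w$ to its flag at $z_w=0$, since both Galois groups are $\widehat\Z'(1)^2\rtimes\Gamma_k$. Starting from $Q$, each vertex is reached through its point $z_w=0$. As $\T_B$ is a tree, the morphism extends step by step.

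Consider now the functors
\[
\mathcal A_\W\longrightarrow\mathcal B_\W\longrightarrow\mathcal D_\W .
\]
Here $\mathcal A_\W$ consists of the tame covers of $F$ that are Kummer at all cut points. The category $\mathcal B_\W$ consists of the families on $\T$ that are clean at almost all points, and clean and toric throughout every $\T_B$. The category $\mathcal D_\W$ consists of the families on $\W$ that are clean at almost all points, with the components at the cut points omitted.

The first functor is well defined by (i), and the second is fully faithful by (ii). The composite is an equivalence by Proposition \ref{patch} and Lemma \ref{kummer}. So the first functor is an equivalence. By Lemma \ref{places}, every tame cover lies in $\mathcal A_\W$ when $\W$ is large. Every family as in the statement lies in $\mathcal B_\W$ when $\W$ is large. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{shear}]
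Use $[\theta_v]$ at the vertices of $\T$, and Proposition \ref{noshear} at its points, with the parameters $(\xi_i,z_i)$ at each $Q_i$. These functors are compatible over the flags. So they give an equivalence between families on $\T$ and families on $\T'$, and it preserves cleanliness.

Let $Y$ be a family of degree $d$, and let $n$ be the prime-to-$p$ part of $d!$. If $Y$ is toric at $v$, then $Y_v$ is split by constants and the $n$-th roots of $\xi_v$ and $z_v$. Its image is split by constants and the $n$-th roots of $\xi_v'(1+z_v')^{s_v}$ and $z_v'$. So the image is toric at $v$ as soon as $n$ divides $s_v$. By \eqref{tozero}, being toric at almost all vertices is preserved, and the same argument applies in the other direction. Lemma \ref{infinite} now gives an equivalence $\Cov(F)\to\Cov(F')$.

The completion of $F$ at $(x)$ is the completion of $F_{Q_1}$ at $(z_1)$, for the first ladder. So the required compatibility is Proposition \ref{noshear}(2).

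It remains to match the places. Those that pass through a point of $\T$ are matched by Proposition \ref{noshear}. By Lemma \ref{places} the others are axes, and we match the axes of corresponding ladders. Let $\p$ be the axis of a ladder and let $Y\in\Cov(F)$. On a large truncation, $Y$ is Kummer at the cut point $B$ on $\p$. For large $i$, the pairs $(x_B,y_B)$ and $(\xi_i,z_i)$ generate the same group of monomials. Therefore
\[
Y(F_\p)=Y(F_B)=Y(F_{Q_i}).
\]
The equivalence preserves the existence of a point over $F_{Q_i}$, which completes the proof.
\end{proof}

\section{The Galois group and the closed fibre}\label{secmain}

\begin{thm}\label{main}
Let $K$ and $K'$ be two-dimensional fields over $k$, with models whose reduced closed fibres are $k$-isomorphic. Then there is an equivalence $\Cov(K)\to\Cov(K')$ that respects places. Hence there are an isomorphism $\alpha:\Gamma_K^t\to\Gamma_{K'}^t$ over $\Gamma_k$ and a bijection $\phi$ of places such that $\alpha$ carries the decomposition groups of each place $\p$ to those of $\phi(\p)$.
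\end{thm}
\begin{proof}
We first extend the isomorphism $E\simeq E'$ to a correspondence. For each vertex $v$, choose uniformizers $\pi_v\in K$ and $\pi_v'\in K'$ that are local equations of $E_v$ at all its nodes. At a node $P\in E_v\cap E_w$, both restrict to uniformizers of $E_w$ at $P$. After multiplying $\pi_v'$ by a function with suitable non-zero values at the nodes, we may assume that the ratio of these restrictions takes the value $1$ at $P$. Put $\theta_v(\pi_v)=\pi_v'$. Then $(\pi_v,\pi_w)$ and $(\pi_v',\pi_w')$ are matched parameters at $P$.

Now use $[\theta_v]$ at the vertices, Theorem \ref{shear} at the finitely many points with non-zero shear, and Proposition \ref{noshear} at all other closed points. We get an equivalence between families on $\X$ and on $\X'$. It preserves cleanliness outside a fixed finite set of points. By Proposition \ref{patch} it restricts to an equivalence $\Cov(K)\to\Cov(K')$. This equivalence respects places, because each place passes through a single closed point.
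\end{proof}

\begin{cor}\label{semistable}
For every two-dimensional field $K$ over $k$, the conclusion of Theorem \ref{main} holds with $K'$ the function field of some curve over $k\lau{t}$ with semistable reduction.
\end{cor}
\begin{proof}
The curve $E$ is projective, nodal and geometrically connected. Its deformations are unobstructed, and one can prescribe the deformation $xy=t$ at each node \cite[\S1]{DM}. So $E$ is the closed fibre of a regular projective curve over $k\pow{t}$ with smooth generic fibre.
\end{proof}

\begin{rmk}\label{inertia}
In general, $\alpha$ cannot preserve the inertia groups of all places. The quotient of $\Gamma_K^t$ by these groups is $\Gamma_k$ for $K=k\lau{x,y}$, and it is $\widehat\Z'(1)\rtimes\Gamma_k$ for $K=k\lau{t}(x)$.
\end{rmk}

\subsection{Recovering the closed fibre}

\begin{thm}\label{converse}
Let $k$ be sub-$\ell$-adic, and let $\alpha:\Gamma_K\to\Gamma_{K'}$ be an isomorphism over $\Gamma_k$. Then $K$ and $K'$ have models with $k$-isomorphic reduced closed fibres.
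\end{thm}

We use the following case of \cite[Theorem 17.1]{Moc}. Consider two smooth projective geometrically connected curves over a sub-$\ell$-adic field $\kappa$. Every isomorphism over $\Gamma_\kappa$ between the absolute Galois groups of their function fields is induced by a $\kappa$-isomorphism of the curves.

Let $L$ and $L'$ be the maximal constant extensions of $K$ and $K'$, so that $\alpha(\Gamma_L)=\Gamma_{L'}$. A \emph{geometric model} is the base change of a model to the strict henselization of $A$, or an iterated blow-up of such a base change. Let $\V$ be the set of vertices of geometric models. In this subsection, $E_v$ denotes the curve over $\bar k$ attached to $v\in\V$.

\begin{lemma}\label{brauer}
For every geometric model $\X$, the residue maps give an exact sequence
\[
0\to\Br(L)[2]\to\bigoplus_{\eta\in\X^{(1)}}k(\eta)^*/k(\eta)^{*2}\to\bigoplus_{P\in\X^{(2)}}\Z/2\Z .
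\]
\end{lemma}
\begin{proof}
This is well known. We use the coniveau spectral sequence and absolute purity \cite{Fuj}. The kernel of the first map is the image of $\HH^2(\X,\mu_2)$, and the homology in the middle is a subquotient of $\HH^3(\X,\mu_2)$. By proper base change, the latter group vanishes. For the same reason, $\HH^2(\X,\mu_2)$ is spanned by the classes of places transversal to the closed fibre. These classes vanish over $L$.
\end{proof}

The \emph{support} of $\beta\in\Br(L)[2]$ is the set of $v\in\V$ where the residue $\partial_v\beta$ is non-trivial. By Tsen's theorem, these are the $v$ for which $\beta$ is non-zero over the completion $L_v$.

Take a geometric model on which the closed fibre and the ramification of $\beta$ have strict normal crossings. At a crossing point, the orders of the two residues have the same parity, by Lemma \ref{brauer}. If they are odd, we call the point \emph{odd}. Let $G_\beta$ be the subgraph of the dual graph formed by the vertices in the support and the odd nodes. A non-trivial residue at a place has odd order, so $G_\beta$ is non-empty if $\beta\neq0$.

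A square class on $\PP^1_{\bar k}$ is determined by its divisor modulo $2$. Hence the exceptional curve of a blow-up lies in the support exactly when the centre is odd. In that case $G_\beta$ changes by subdividing an edge or adding a leaf.

\begin{lemma}\label{neukirch}
The isomorphism $\alpha$ matches the decomposition groups in $\Gamma_L$ and $\Gamma_{L'}$ of the vertical valuations, and also their inertia groups. It induces a $\Gamma_k$-equivariant bijection $\psi:\V\to\V'$.
\end{lemma}
\begin{proof}
A decomposition group $D$ of $v\in\V$ is isomorphic to $\widehat\Z\times\Gamma_{\bar k(E_v)}$. The second factor is free of infinite rank, so the inertia group is the centre of $D$. Choose a subgroup $H\simeq\Z_2^2$ of $\alpha(D)$ that meets its centre non-trivially. Let $M$ be the fixed field of $H$, and let $\beta\neq0$ in $\Br(M)[2]$. The class $\beta$ comes from a finite subextension $L_0$ of $M/L'$.

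The valuations $w$ of $\overline{L'}$ that dominate $A'$ form a compact space for the constructible topology. The group $\Gamma_{L'}$ acts continuously on it, with stabilizers $D_w$. For each finite subextension $L_1$ of $M/L_0$, consider the set of $w$ such that $\beta$ is non-zero on $D_w\cap\Gamma_{L_1}$. This set is non-empty, because $\beta$ has non-empty support over $L_1$, which is a field of the same kind as $L'$. It is closed. Indeed, if $\beta$ vanishes on $D_w\cap\Gamma_{L_1}$, it vanishes on an open subgroup $U$ containing this group, and the condition $D_w\cap\Gamma_{L_1}\subseteq U$ is open.

By compactness, $\beta$ is non-zero on $D_w\cap H$ for some $w$. So $D_w\cap H\neq1$. The valuation $w$ has rank at most two \cite{Abh}, and we replace it by its coarsening of rank one.

Distinct valuations of rank one have decomposition groups with trivial intersection \cite[(12.1.3)]{NSW}. So $D_w$ contains the centralizer of each of its non-trivial elements. This gives first $H\subseteq D_w$, and then $\alpha(D)\subseteq D_w$.

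If $w$ lies over a place, then $D_w\simeq\widehat\Z^2$. If its residue field is $\bar k$, then $D_w$ is an inertia group and is again abelian. Since $D$ is not abelian, $w$ is centred on the closed fibre and its residue field is transcendental over $\bar k$. So $w$ is vertical \cite{Abh}. The same argument for $\alpha^{-1}$, with the trivial intersection property, gives $\alpha(D)=D_w$.
\end{proof}

In particular, $\psi$ preserves supports. Let $T\subset\V$ be finite. Two elements of $\V\setminus T$ are \emph{$T$-equivalent} if they are joined by a path avoiding $T$ in the dual graph of a geometric model that contains them and $T$. This does not depend on the model, because a blow-up subdivides an edge or adds a leaf. A $T$-class \emph{touches} $v\in T$ if its elements are $(T\setminus\{v\})$-equivalent to $v$.

\begin{lemma}\label{classes}
The bijection $\psi$ carries $T$-classes to $\psi(T)$-classes.
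\end{lemma}
\begin{proof}
Let $\beta\neq0$. We claim that $G_\beta$ is disconnected if and only if $\beta$ is a sum of two non-zero classes with disjoint supports. If $G_\beta$ is disconnected, we split the residues of $\beta$ according to its connected components and apply Lemma \ref{brauer}. Conversely, if $\beta=\beta_1+\beta_2$ with disjoint supports, then $G_\beta=G_{\beta_1}\sqcup G_{\beta_2}$ on a large model. So $\alpha$ preserves the connectedness of $G_\beta$.

Next, every simple path in a dual graph is of the form $G_\beta$. Choose a place transversal to the closed fibre at a general point of each end of the path. Each curve of the path now carries two marked points. Since its Jacobian is divisible, it has a function of odd order exactly at these two points. With the non-trivial square classes at the two places, these functions are the residues of a class $\beta$, by Lemma \ref{brauer}.

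So two distinct vertices are $T$-equivalent if and only if they lie in the support of some $\beta$ such that $G_\beta$ is connected and the support avoids $T$. This condition is preserved by $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}]
Fix a model $\X_0'$ of $K'$. Choose a model $\X$ of $K$, with set of geometric components $T$, such that $\psi(T)$ contains the geometric components of $\X_0'$. By blowing up $\X_0'$, choose a model $\X'$ on which the elements of $\psi(T)$ appear as pairwise disjoint curves. Let $\bar E$ and $\bar E'$ be the reduced geometric closed fibres of $\X$ and $\X'$.

\textbf{Step 1:} matching the points.

The $T$-classes correspond, by taking centres, to the closed points of $\bar E$. On the other side, the components of $\bar E'$ outside $\psi(T)$ form disjoint trees of rational curves. Each tree meets each curve of $\psi(T)$ at most once, since every cycle of the dual graph contains at least two vertices of $\X_0'$. The $\psi(T)$-classes correspond to these trees and to the closed points of $\bar E'$ outside them.

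So on both sides the points of a curve are in bijection with the classes that touch it. By Lemma \ref{classes}, we get $\Gamma_k$-equivariant bijections
\[
g_v:E_v(\bar k)\to E'_{\psi(v)}(\bar k)\qquad(v\in T).
\]
For a node $P\in E_v\cap E_w$, one of the trees joins $g_v(P)$ to $g_w(P)$ and meets no other curve of $\psi(T)$. Each of the remaining trees is attached at a single point.

\textbf{Step 2:} the maps $g_v$ are algebraic.

Let $k_v$ be the field of definition of $E_v$. The decomposition group of $v$ in $\Gamma_K$ is the normalizer of its decomposition group in $\Gamma_L$. Modulo inertia, it is the absolute Galois group of the function field of $E_v$ over $k_v$. By Lemma \ref{neukirch} and Mochizuki's theorem, the isomorphism that $\alpha$ induces on this quotient comes from an isomorphism $f_v:E_v\to E'_{\psi(v)}$. The residue map is defined in terms of the decomposition and inertia groups. So $f_v$ carries $\partial_v\beta$ to the residue of the corresponding class over $L'$.

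Let $U$ be the class that touches $v$ at $P$. We claim that $P$ is the only point of $E_v$ at which $\partial_v\beta$ has even order for every $\beta$ whose support avoids $U$. If the order at $P$ is odd, then on a large model the neighbour of $v$ at $P$ lies in $U$ and in the support. If $P_1\neq P$, choose a third point $P_2$ and blow up $P_1$ and $P_2$. The two new vertices and $v$ form a path. The class attached to this path in the proof of Lemma \ref{classes} has a residue of odd order at $P_1$, and its support avoids $U$.

The same characterization holds for $\psi(v)$ and $\psi(U)$. Hence $f_v=g_v$ on points.

\textbf{Step 3:} building the model.

We have shown that $\bar E'$ is obtained from $\bar E$, equivariantly, by inserting a chain of rational curves at each node and then attaching trees of rational curves. The stabilizer in $\Gamma_k$ of a node $P$ fixes its two branches, since the components of $E$ are smooth. So it fixes every curve and every node of the inserted chain. The chain therefore consists of projective lines over $k(P)$, glued at rational points. Blowing up $P$ and the resulting nodes the right number of times produces the same chain.

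We add the remaining curves one Galois orbit at a time, moving outwards. Each has the same stabilizer as its point of attachment $Q$, so it is a projective line over $k(Q)$. Adding it is the effect of blowing up $Q$. We end with a model of $K$ whose reduced closed fibre is $k$-isomorphic to that of $\X'$.
\end{proof}

\section{Weak approximation and reocurrence}\label{secapp}

A finite $K$-group $G$ has \emph{approximation} in a finite set of places $S$ if the map
\[
\HH^1(K,G)\to\prod_{\p\in S}\HH^1(K_\p,G)
\]
is surjective. This expresses weak approximation in $S$ for $\mathrm{SL}_n/G$; see \cite[\S4.2]{Gam}. The group has \emph{very weak approximation} if this holds for all $S$ disjoint from some fixed finite set.

\begin{thm}\label{transfer}
Keep the notation of Theorem \ref{main}. Let $G$ be a finite $K$-group of order prime to $p$ that is split by a tame extension. Let $G'$ be the $K'$-group obtained from $G$ through $\alpha$. Then $G$ has approximation in $S$ if and only if $G'$ has approximation in $\phi(S)$. In particular, $G$ has very weak approximation if and only if $G'$ does.
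\end{thm}
\begin{proof}
The maximal tame extension of $K$ has no non-trivial Galois extension of degree prime to $p$. So $\HH^1(K,G)=\HH^1(\Gamma_K^t,G)$. In the same way, $\HH^1(K_\p,G)$ is computed on the tame Galois group of $K_\p$ for its valuation of rank two. The corresponding extension of $K_\p$ is generated by constants and roots of elements of $K$. So this group maps isomorphically onto a decomposition group of $\p$ in $\Gamma_K^t$. Hence $\alpha$ identifies the restriction maps for $G$ and for $G'$.
\end{proof}

When $p=0$ there is no condition on $G$. By Corollary \ref{semistable}, every approximation problem over a field of type (b) is then equivalent to one over a field of type (a).

\begin{cor}\label{witt}
In the situation of Theorem \ref{main}, suppose that $p\neq2$. Then there is an isomorphism between the Witt rings of $K$ and $K'$ that preserves the dimensions of anisotropic forms.
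\end{cor}
\begin{proof}
The maximal tame extension is quadratically closed. So inflation from $\Gamma_K^t$, with coefficients in $\Z/2\Z$, is bijective in degree one and injective in degree two. Thus $\alpha$ gives an isomorphism of square class groups that preserves $-1$ and the vanishing of quaternion symbols. By Harrison's criterion (see \cite{PSCL}), applying it to the coefficients of diagonal forms gives an isomorphism of Witt rings.
\end{proof}

If $k$ is finite, function fields of curves over $k\lau{t}$ are $C_3$. Corollaries \ref{semistable} and \ref{witt} therefore give another proof of the theorem of Parimala and Suresh \cite{PS}: over the function field of a $p$-adic curve with $p$ odd, quadratic forms in nine variables are isotropic. Corollary \ref{witt} also shows that $k\lau{x,y}$ and $k\lau{t}(x)$ have the same $u$-invariant and the same Pythagoras number when $p\neq2$; compare \cite{Hu}.

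The finer reocurrence theorem of \cite[\S3.1]{Gam} gives isomorphisms between local Galois groups that are compatible with a given finite extension, under a hypothesis on automorphisms of absolute Galois groups. For tame extensions, we can compare decomposition groups by automorphisms of the global group, and no such hypothesis is needed.

\begin{prop}\label{reoc}
Let $L/K$ be a finite tame Galois extension and let $\p$ be a place that is unramified in $L$. For infinitely many places $\q$, there is an automorphism of $\Gamma_K^t$ that induces the identity on $\Gal(L/K)$ and carries a decomposition group of $\p$ to one of $\q$.
\end{prop}
\begin{proof}
Choose a model on which $E$, $\p$ and the ramified places have strict normal crossings. Then $\p$ is given by $y=0$ at a smooth point $P\in E_v$ of $E$ with parameters $(x,y)$, and $L$ is clean at $P$. For $i\geq1$, the elements $y$ and $y+x^i$ have the same class in $\gr K_{v,P}$.

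At $P$, apply Proposition \ref{noshear} to the parameters $(x,y)$ and $(x,y+x^i)$. Elsewhere use the identity. By Proposition \ref{patch} we get an autoequivalence of $\Cov(K)$ that matches $\p$ with the place $y+x^i=0$. By Lemma \ref{kummer}, it is isomorphic to the identity on covers that are clean at $P$. So the associated automorphism is inner on $\Gal(L/K)$, and we correct it by an inner automorphism.
\end{proof}

\end{document}
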